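\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}\par\medskip}
\newcommand{\stat}[2]{\medskip\noindent{\bf #1.} {\it #2}\par\medskip}
\newcommand{\qed}{\hfill$\square$\par\medskip}
\begin{document}
\centerline{\bf Continuous transition of the Potts model with any number of states}
\centerline{\bf on the Voronoi-Delaunay random lattice}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\small Abstract: We study the ferromagnetic $q$-state Potts model on the Delaunay triangulation of a planar Poisson process, with couplings $J(r)=e^{-ar}$. We prove that for every $q\ge2$ and every $a\ge0$ the quenched spontaneous magnetization is a continuous function of the temperature and vanishes at the critical point. This includes $a=0$, where the disorder is purely topological and where simulations and scaling arguments have indicated a first-order transition for $q>4$. At the critical point all Fortuin-Kasteleyn clusters are finite, but their mean diameter is infinite. The proof uses sites of degree three to obtain a weak FKG inequality for the disorder average, and it does not need self-duality.}

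\head{Introduction}

The subject of this paper is the order of the phase transition of the Potts model on the two-dimensional Voronoi-Delaunay random lattice (VDRL). On the square lattice the transition is continuous for $q\le4$ \cite{dst} and of first order for $q>4$ \cite{dghmt}. Harris \cite{harris} and Imry and Wortis \cite{iw} argued that quenched disorder can change the nature of a transition. Aizenman and Wehr \cite{aw} proved that independent random couplings remove the latent heat in two dimensions, which by itself does not exclude a jump of the magnetization. Chayes and Shtengel \cite{cs} showed that the magnetization vanishes at self-dual points of such models, and Su and Sun \cite{ss} determined the rounding length for weak self-dual disorder. These theorems concern random couplings on a fixed lattice.

The VDRL has appeared to be an exception. Janke and Villanova \cite{jv} found numerically that the transition stays of first order for $q=8$. With couplings $e^{-ar}$, Lima et al.\ \cite{lima0} and Lima \cite{lima} reported a first-order transition at $a=0$ and a continuous one at $a=0.5$ and $1$. The latter paper treats $q=6$ and $8$, places the crossover for $q=8$ at $0.20\le a_c\le0.27$, and asks whether this threshold depends on the system size. Jacobsen and Cardy \cite{jc} and Barghathi and Vojta \cite{bv} explained the survival of first-order transitions by Euler's formula, which suppresses the fluctuations of the total coordination number.

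Here we prove that in the infinite system the magnetization is continuous for all $q$ and all $a\ge0$. There are two obstacles. The lattice is not self-dual, so the critical point is not known. Moreover, adding a point both creates and destroys edges, so the averaged law has no evident FKG inequality.

\head{Model and method}

Let $\eta$ be a Poisson process of unit intensity in the plane. Two of its points are joined by a straight edge if they lie on the boundary of an open disc containing no point of $\eta$. This gives the Delaunay triangulation. The Hamiltonian is
\begin{equation}
-H=\sum_{e=\langle i,j\rangle}J_e\,\delta_{\sigma_i\sigma_j},\qquad J_e=e^{-a|e|},
\end{equation}
and $K=1/k_BT$. The symbols $\PP$ and $\E$ refer to the environment $\eta$. Constants $c,C>0$ may depend on $q$, $a$ and $K$.

We use the random-cluster representation \cite{grimmett,ghm}. A configuration $\omega$ has weight $q^{\#\text{clusters}}\prod_{e\text{ open}}v_e$, with activities $v_e=e^{KJ_e}-1$, and $q$ may be any real number greater than $1$. For a bounded set $V$, let $\phi^0_V$ and $\phi^1_V$ be the measures on the edges contained in $V$, with all other edges closed or open, respectively. Their infinite-volume limits are $\phi^0$ and $\phi^1$. The spontaneous magnetization and the critical point are
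\begin{equation}
m(K)=\E\sum_{x\in\eta\cap[0,1]^2}\phi^1(x\leftrightarrow\infty),\qquad K_c=\inf\{K:m(K)>0\}.
\end{equation}
In a fixed environment we use freely the FKG inequality, the domain Markov property, and monotonicity in the activities and in the domain. We also use finite energy: given all other edges, each state of $e$ has probability at least $e^{-C(1+|e|)}$.

\medskip\noindent{\it Circuits.}
Let $B(x,r)$ be the open disc, $B_r=B(0,r)$, $\Lambda_r=[-r,r]^2$ and $A(x,r)=\{y:r<|y-x|<2r\}$. A curve is {\it open} if it lies in the union of the open edges, and {\it vacant} if it avoids this union. Let $\cC(x,r)$ and $\cC^*(x,r)$ be the events that $A(x,r)$ contains an open, respectively vacant, circuit around $x$.

Let $\phi$ be a random-cluster measure, with any boundary condition, on a domain containing $B(x,2r)$. If $E$ is increasing and depends on the edges meeting $B(x,r)$, exploration from the outside gives
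\begin{equation}\label{out}
\phi(E\mid\cC(x,r))\ge\phi^1_{B(x,2r)}(E),\qquad
\phi(E\mid\cC^*(x,r))\le\phi^0_{B(x,2r)}(E).
\end{equation}
If $D$ is decreasing and depends on the edges not contained in $B(x,2r)$, exploration from the inside gives
\begin{equation}\label{in}
\phi(D\mid\text{all edges in }B(x,r)\text{ open})\ge\phi(D\cap\cC(x,r))\ge\phi^0_{A(x,r)}(\cC(x,r))\,\phi(D).
\end{equation}

\medskip\noindent{\it Regularity.}
The environment is {\it $r$-regular} near a set if every disc of radius $r/1000$ centered within distance $r$ of the set contains a point of $\eta$. The edges meeting the set are then shorter than $r/100$. These edges, and regularity itself, are determined by the points within distance $2r$ of the set. For a set of diameter $R\ge r\ge1$, regularity fails with probability at most $CR^2e^{-cr^2}$.

\medskip\noindent{\it Switches.}
Divide the plane into unit cells. In each cell draw four discs of radius $10^{-4}$: one at the center, and three at distance $1/10$ from it, forming an equilateral triangle. The cell $Q$ is a {\it switch} if it has exactly one point in each outer disc (the {\it corners}), at most one in the middle disc (the {\it center}), and no other point. A center is joined exactly to the three corners, by three {\it spokes}, because the circumdiscs of the three small triangles are empty and lie in $Q$. Deleting the center changes no other edge.

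Let $\zeta_Q=1$ if the center is present and $\zeta_Q=0$ otherwise. Let $\xi_Q$ record everything else in $Q$, including the position of the center, which is sampled independently if the center is absent. In other cells $\zeta_Q$ is a dummy variable. The $\xi_Q$ and $\zeta_Q$ are then all independent, and $\zeta_Q$ is Bernoulli with a fixed parameter $p_0\in(0,1)$.

Deleting a center is equivalent to conditioning its spokes to be closed. So the expectation of an increasing function $f$ increases with $\zeta$, and for each spoke $e$ of $Q$,
\begin{equation}\label{spoke}
\phi_{\zeta_Q=1}(f)-\phi_{\zeta_Q=0}(f)\ge\Cov_{\zeta_Q=1}(f,\omega_e).
\end{equation}
For a vertex $u$ put $\kappa(u)=\sum_{e\ni u}(1+|e|)$. The next lemma is the place where $q>1$ is needed.

\stat{Lemma 1}{Let $e,e'$ share a vertex $u$ whose adjacent faces lie in the domain of $\phi$. For increasing $f$, $\Cov(f,\omega_e)\le e^{C\kappa(u)}\Cov(f,\omega_{e'})$.}

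\noindent{\it Proof.} Conditioning on $\omega_e$ and using FKG gives
\[
\Cov(f,\omega_{e'})\ge\Cov(f,\omega_e)\Cov(\omega_e,\omega_{e'}).
\]
By FKG again, $\Cov(\omega_e,\omega_{e'})$ is at least the mean of the conditional covariance given all other edges, which is nonnegative. With probability at least $e^{-C\kappa(u)}$, the cycle of neighbors of $u$ is open and the other edges at $u$ are closed. The four states of $(e,e')$ then have weights $q,v_e,v_{e'},v_ev_{e'}$. The conditional covariance is therefore
\[
\frac{(q-1)v_ev_{e'}}{(q+v_e+v_{e'}+v_ev_{e'})^2}\ge e^{-C\kappa(u)}.
\]
\qed

We shall use the following theorem of Liggett, Schonmann and Stacey \cite{lss}. A site process on $\mathbb Z^2$ dominates Bernoulli percolation of density $0.99$ if each site is occupied with probability close enough to $1$, conditionally on all sites beyond a fixed distance.

\stat{Lemma 2}{For each $M\ge2$ there is $\gamma_M>0$ with the following property. If $\E\phi^0_{B_{Mn}}(\cC(0,n))>1-\gamma_M$ for some $n\ge1/\gamma_M$, then under $\phi^0$ every bounded set is almost surely surrounded by an open circuit belonging to an infinite cluster.}

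\noindent{\it Proof.} Call $x\in n\mathbb Z^2$ good if the environment is $n$-regular near $B(x,Mn)$ and $\phi^0_{B(x,Mn)}(\cC(x,n))\ge1-\sqrt{\gamma_M}$. Apply \cite{lss} first to the good sites. Then apply it, in a fixed environment, to the sites that are not good or at which $\cC(x,n)$ occurs. The sites at which $\cC(x,n)$ occurs thus dominate Bernoulli percolation of density $0.98$. Circuits of neighboring sites intersect, so the claim follows. \qed

For $K$ large the hypothesis holds, so $K_c<\infty$. Similarly, in Bernoulli percolation of small density on the VDRL, a large fixed block is likely to be regular and to meet no open edge. Hence $\cC^*(0,r)$ has probability tending to $1$ in that model, and $K_c>0$.

\medskip\noindent{\it Soft boundary.}
Let $\psi_R$ be the infinite-volume wired measure in which $v_e$ is multiplied by a small constant $\varepsilon$ for each edge not contained in $\Lambda_R$. Here $\Lambda_R$ is empty for $R<0$, and $\psi_\infty=\phi^1$. The weakened edges are dominated by Bernoulli percolation of small density. So $\cC^*(0,2R)$ has conditional probability $1-o(1)$ given the edges in $B_{2R}$. By (\ref{out}), for all increasing $E$ depending on those edges,
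\begin{equation}\label{soft}
\phi^0_{\Lambda_R}(E)\le\psi_R(E)\le(1+o(1))\,\phi^0_{B_{4R}}(E).
\end{equation}
The term $o(1)$ does not depend on $E$ and tends to $0$ in probability as $R\to\infty$. We write $P_R=\E\psi_R$.

\head{Cluster crossings in the two-dimensional Potts model on VDRL}

Color black the open edges and every triangle bounded by three open edges, whether or not it is a face. Color the rest of the plane white. White curves are vacant. With probability tending to $1$, all triangles meeting $B_{Cn}$ have diameter $o(n)$, and black curves can then be replaced by open curves within distance $o(n)$. We use this without comment.

A {\it crossing event} asks that a curve of a given color join two given disjoint arcs of $\partial\Omega$ within $\Omega$. Here $\Omega$ is an axis-parallel rectangle of aspect ratio at most $10$. An axis-parallel open square may be removed from it, provided that its distance to the sides is at least its half-side.

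For a function $G$ of the environment with values in $[0,1]$, put
\[
\cL(G)=-\E\log\E[G\mid\xi].
\]
If $G_1,\dots,G_k$ are all increasing in $\zeta$, or all decreasing, then FKG for the independent variables $\zeta_Q$ and Jensen's inequality give
\begin{equation}\label{sub}
\cL\Big(\prod_iG_i\Big)\le\sum_i\cL(G_i),\qquad \E G\ge e^{-\cL(G)}.
\end{equation}

\stat{Lemma 3}{Let $f$ be a crossing event or the complement of one. Let $F=\psi(f)$, where $\psi$ is a translate of some $\psi_R$, and let $G=F$ or $G=1/(1+\theta F)$ with $\theta>0$. If $\E G\ge x>0$, then $\cL(G)\le C(x)$, uniformly in $f$, $\psi$ and $\theta$.}

\noindent{\it Proof.} Add a constant in $(0,1)$ to $G$, and write $G=g(F)$. No estimate will depend on this constant, so it can be sent to $0$ at the end. Put $U=\log(2/\E[G\mid\xi])$. It suffices to prove
\begin{equation}\label{var}
\Var U\le C(1+\E U).
\end{equation}
Indeed, $U\le\log(4/x)$ with probability at least $x/2$, so (\ref{var}) and Chebyshev's inequality bound $\E U$.

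For a cell $Q$ put
\[
I_Q=\big|\E[G\mid\xi,\zeta_Q=1]-\E[G\mid\xi,\zeta_Q=0]\big|\big/\E[G\mid\xi].
\]
Given $\xi$, the law of $\zeta$ reweighted by $G$ has relative entropy at most $U$. Superadditivity of relative entropy and Pinsker's inequality give the level-one inequality (compare \cite{tal})
\begin{equation}\label{level}
\sum_QI_Q^2\le CU.
\end{equation}
We shall bound the effect of resampling one $\xi_Q$ by the influence of a nearby switch.

{\it Step 1: a ring around $Q$.} For a large integer $\rho$, let $S$ be the square of $(2\rho+1)^2$ cells centered on $Q$, and let $h=\lceil(\log\rho)^{2/3}\rceil$. The {\it ring} consists of the cells within distance $h$ of $\partial S$. Let $W$ be the set of endpoints of the edges meeting $\partial S$. These edges connect $W$. Call the ring {\it tame} if:

(a) every disc of radius $h/100$ in it contains a point of $\eta$ that is not a center;

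(b) $\sum_{u\in W}\kappa(u)\le C_0\rho$ when all centers are present;

(c) some switch $Q'\subset S$ has a corner in $W$.

\noindent Because of (a), tameness depends only on $\xi$ in the ring. Condition (a) fails with probability at most $C\rho e^{-ch^2}$. The sum in (b) is at most a sum of contributions from the unit segments of $\partial S$. These have bounded second moments, and they are $Ch$-dependent once each is multiplied by the indicator of (a) near its segment. So for large $C_0$, (b) fails with probability $O(h/\rho)$. Condition (c) holds if two switches face each other across $\partial S$ and the surrounding cells are empty, so it fails with probability at most $e^{-c\rho}$.

A large ring is therefore tame with probability at least $1-\rho^{-1/2}$. Take a sequence of disjoint rings around $Q$ with spacing of order $h$, and let $\rho_Q$ be the radius of the first tame one. By independence,
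\begin{equation}\label{tail}
\PP(\rho_Q\ge\rho)\le C\exp\big(-c\rho(\log\rho)^{1/3}\big).
\end{equation}

{\it Step 2: comparison with the switch.} Call $(Q,\rho)$ {\it exceptional} if $S$ meets two sides of $\Omega$ or contains an endpoint of one of the two arcs. For each $\rho$ at most $C\rho^2$ cells $Q$ are exceptional. Suppose first that $(Q,\rho)$ is not exceptional and that the ring is tame.

Let $\Delta$ be the set of edges, other than spokes, with an endpoint in $W$. Let $F^+\ge F^-$ be the conditional probabilities of $f$ given that $\Delta$ is entirely open or entirely closed, in the appropriate order. Under either condition $\partial S$ has a single color, and the law of the coloring outside $S$ does not depend on the environment enclosed by the ring. The colors inside $S$ are irrelevant to $f$: a curve of the color of $\partial S$ can be rerouted along the connected set $\partial S\cap\Omega$, and a curve of the other color cannot enter $S$. So $F^\pm$ depend neither on the environment enclosed by the ring nor on $\zeta_{Q'}$. By FKG and finite energy,
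\begin{equation}\label{sand}
\max(F^-,e^{-C\rho}F^+)\le F\le F^+.
\end{equation}
The sum $\sum_{e\in\Delta}\omega_e$ remains increasing after we subtract $1_{\Delta\text{ open}}$ or add $1_{\Delta\text{ closed}}$. Hence FKG and finite energy give
\[
F^+-F^-\le e^{C\rho}\sum_{e\in\Delta}|\Cov(f,\omega_e)|.
\]
Apply this with $\zeta_{Q'}=1$. Use Lemma 1 along a path in $W$ from $e$ to a spoke of $Q'$, and then (\ref{spoke}). This gives
\begin{equation}\label{cone}
F^+-F^-\le e^{C\rho}\,|F(\zeta_{Q'}=1)-F(\zeta_{Q'}=0)|.
\end{equation}
On the interval (\ref{sand}), both $g$ and $|g'|$ vary by a factor at most $e^{C\rho}$. Put
\[
\Theta=\E\big[\,|g'(F^+)|(F^+-F^-)\mid\xi\big]\big/\E[g(F^+)\mid\xi],
\]
and let $U^Q$ be $U$ with $\xi_Q$ resampled. Then (\ref{sand}) and (\ref{cone}) give $|U-U^Q|\le e^{C\rho}\Theta$ and $\Theta\le e^{C\rho}I_{Q'}$. The event $\{\rho_Q\ge\rho\}$ depends only on the earlier rings, so it is independent of $\Theta1_{\text{tame}}$. Therefore
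\begin{equation}\label{one}
\E\big[(U-U^Q)^2;\rho_Q=\rho\big]\le e^{C\rho}\,\PP(\rho_Q\ge\rho)\sum_{Q'\subset S}\E I_{Q'}^2.
\end{equation}

{\it Step 3: summation.} If $(Q,\rho)$ is exceptional and the ring is tame, force $\Delta$ and all edges inside $S$ into the state favorable to $f$. The resulting probability of $f$ does not depend on $\xi_Q$. Finite energy gives $|U-U^Q|\le C\rho(\rho+N_S)$, where $N_S$ counts the points of $S$ in the two environments. By Cauchy-Schwarz and (\ref{tail}), all exceptional pairs together contribute at most $C$ to $\sum_Q\E(U-U^Q)^2$. By (\ref{one}), (\ref{tail}) and (\ref{level}), the other pairs contribute at most $C\E U$. The Efron-Stein inequality now gives (\ref{var}). \qed

Lemma 3, FKG and (\ref{sub}) give the {\it weak FKG inequality}. If $k$ crossing events or complements of crossing events are all increasing or all decreasing, and each has $P_R$-probability at least $x$, then their intersection has probability at least $c(k,x)>0$.

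Let $\mathsf C_n$ and $\mathsf V_n$ be the left-right and top-bottom crossings of $[-6n,6n]\times[-n,n]$. Black $\mathsf C_n$ is the complement of white $\mathsf V_n$, and conversely. The next lemma and its proof follow K\"ohler-Schindler and Tassion \cite{kst}. We give the argument because their theorem assumes the exact FKG inequality.

\stat{Lemma 4}{Let $n\ge4$. If $P_R(\text{black }\mathsf V_n)\ge x$, then $P_{R+Cn}(\text{black }\mathsf C_n)\ge c(x)>0$, with $C$ an absolute constant. The same holds for white, with $R-Cn$ in place of $R+Cn$.}

\noindent{\it Proof.} Below, $g$ denotes positive nondecreasing functions on $(0,1)$ with $g(1-)=1$. Two rules hold for a bounded number of crossing events of one color. If each has probability at least $x$, their intersection has probability at least $g(x)$. If their union has probability at least $x$, one of them has probability at least $g(x)$. Both rules follow from the union bound and weak FKG.

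We say that some events {\it yield} another if a lower bound $x$ on their probabilities gives a lower bound $g(x)$ on its probability. The law $P_R$ has the symmetries of the square. A translation by $z$ is paid for by moving $R$ by $|z|$ in the direction favorable to the color. We suppress $R$ until the last step. For a fixed color and $2k\le\ell$, define:

$\mathsf A_\ell$: in $[-1.01\ell,1.01\ell]\times[-\ell,\ell]$, the two targets $[-0.01\ell,0.01\ell]\times\{\pm\ell\}$ are joined;

$\mathsf B_\ell$: in the same rectangle, the two boundary arcs between the targets are joined;

$\mathsf Q_{\ell,k}$: in $[-1.4\ell,1.1\ell]\times[-\ell,\ell]$, the square $\Lambda_k$ is joined to the left side;

$\mathsf E_{\ell,k}$: in $[-1.1\ell,1.1\ell]\times[-\ell,\ell]$ minus the interior of $\Lambda_k$, the segment $[-0.1\ell,0.1\ell]\times\{-\ell\}$ is joined to the top.

\noindent Almost surely, $\mathsf A_\ell$ in one color is the complement of $\mathsf B_\ell$ in the other.

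{\it Step 1.} Consider a rectangle of height $2\ell$ and width at most $3\ell$. Call a curve in it {\it lopsided} if it starts on the bottom, at least $0.01\ell$ to the right of the vertical axis of symmetry, and ends on the boundary, at least $0.01\ell$ to the left of that axis. This event and its mirror image together give an arch over the middle of the bottom side. A bounded number of horizontal translates of such arches give $\mathsf C_\ell$. A lengthwise crossing of fixed aspect ratio greater than $1$ also yields $\mathsf C_\ell$, by the usual gluing with crossings of squares.

On $\mathsf B_\ell$ there is a lengthwise crossing or, up to symmetry, a lopsided curve. So $\mathsf B_\ell$ yields $\mathsf C_\ell$. If $\mathsf E_{\ell,k}$, $\mathsf Q_{\ell,k}$ and the mirror image of $\mathsf Q_{\ell,k}$ all occur, the first curve meets one of the other two. This produces a lopsided curve in the rectangle of $\mathsf Q_{\ell,k}$, or its mirror image. So $\mathsf E_{\ell,k}$ and $\mathsf Q_{\ell,k}$ yield $\mathsf C_\ell$.

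{\it Step 2.} Suppose that the translates $\mathsf A_\ell\pm(0.05\ell,0)$ and $\mathsf A_{1.9\ell}+(0,0.9\ell)$ occur. The long curve starts between the two short ones. Up to height $\ell$ it either meets one of them or stays between them. In both cases, some curve from $[-0.1\ell,0.1\ell]\times\{-\ell\}$ to the top of $[-1.1\ell,1.1\ell]\times[-\ell,\ell]$ is connected to height $2.8\ell$. If it avoids the interior of $\Lambda_k$, then $\mathsf E_{\ell,k}$ occurs. Otherwise a rotated $\mathsf Q_{2\ell,k}$ occurs. For $\ell=k$ the long curve alone gives a rotated $\mathsf Q_{2k,k}$.

{\it Step 3.} Let $s=2^{-i}n$. We claim that $\mathsf C_s$, together with $\mathsf A_\ell$ and $\mathsf A_{1.9\ell}$ for $\ell=s,2s,\dots,n/2$, yields $\mathsf C_n$, uniformly in $i$. Let all these events have probability at least $x$. By Step 2 there is $y=g(x)\le x$ such that $\mathsf E_{\ell,k}$ or $\mathsf Q_{2\ell,k}$ always has probability at least $y$. By Step 1 there is $z=g(y)\le x$ such that, if $\mathsf E_{\ell,k}$ and $\mathsf Q_{\ell,k}$ have probability at least $y$, then $\mathsf C_\ell$ has probability at least $z$.

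Let $k$ be the largest of $s,2s,\dots,n$ for which $\mathsf C_k$ has probability at least $z$. If $k\ge n/2$ we are done. Otherwise, induction shows that $\mathsf Q_{\ell,k}$ has probability at least $y$ for $\ell=2k,4k,\dots,n$. Four copies of $\mathsf C_k$ give a circuit in $\Lambda_{3k}$ that joins $\mathsf Q_{n,k}$ to its mirror image. The result is a crossing of aspect ratio $1.4$, and the claim follows. Each use of Step 2 starts afresh from the events $\mathsf A$, so the shifts of $R$ do not accumulate. Their total is at most $C'n$.

{\it Step 4.} Let $x_1>0$ be small, and examine $\ell=n/2,n/4,\dots$ under $P_{R+2C'n}$. Stop when $\mathsf B_\ell$ or $\mathsf B_{1.9\ell}$ has black probability at least $x_1$ or white probability at least $1-x_1$. By finite energy this happens by the time $\ell\le2$. At all earlier scales the events $\mathsf A$ have black probability above $x_1$ and white probability above $1-x_1$.

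Apply Steps 1 and 3 with $s=2\ell$. If white caused the stop, then $P_R(\text{white }\mathsf C_n)\ge g(1-x_1)>1-x$, contrary to the hypothesis. So black caused it, and $P_{R+4C'n}(\text{black }\mathsf C_n)\ge g(x_1)$. The proof for white is the same. \qed

Taking complements in Lemma 4, we obtain along any sequence of pairs $(R,n)$
\begin{equation}\label{high}
P_R(\text{white }\mathsf C_n)\to0\quad\Longrightarrow\quad P_{R+Cn}(\text{black }\mathsf C_n)\to1.
\end{equation}

\head{Results and Discussion}

\stat{Theorem}{Let $q>1$ and $a\ge0$.

(i) The magnetization $m(K)$ is continuous in $K$. In particular $m(K_c)=0$.

(ii) For each $K$, almost surely $\phi^0=\phi^1$. For integer $q$, the Potts model at $K_c$ almost surely has a unique Gibbs state.

(iii) At $K_c$, almost surely all clusters are finite and every point is surrounded by infinitely many of them. The largest diameter of a cluster meeting the unit square has infinite mean under $\E\phi^1$.}

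The proof has two parts. The first excludes a system that is disordered in free boxes and ordered in wired boxes at all large scales. The second shows that an ordered system then satisfies the criterion of Lemma 2. Define
\begin{align*}
\alpha_n&=\phi^0_{B_{4n}}(B_{2n}\text{ contains an open curve of diameter at least }n/3),\\
\beta_n&=\phi^1_{B_{4n}}(B_{2n}\text{ contains a vacant curve of diameter at least }n/3).
\end{align*}

\stat{Proposition 1}{For every $K>0$, $\limsup_n\E(\alpha_n+\beta_n)>0$.}

We compare the influence of the boundary with the cost of an interface, as in \cite{aw,ap}. Defects of probability $\epsilon$ reduce the influence by a fraction $O(\epsilon^{9/10})$. They reduce the cost by the larger fraction $c\epsilon^{2/3}$, because an interface can make detours to visit them. A similar balance between detours and gains appears in \cite{dw,ss}.

\medskip
\noindent{\it Proof.} Suppose that $\E(\alpha_n+\beta_n)\to0$. The scales $n,N,s$ in this proof are powers of $2$. Let $\epsilon_n$ be the largest power of $1/8$ not exceeding $\max(\E\alpha_n,\E\beta_n,n^{-1/10})$.

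{\it Step 1: the boundary influence decays slowly.} Fix a large $n_0$. For $x\in\mathbb Z^2$, let $\mathcal N_x$ be the event that the environment is $n_0$-regular near $B(x,n_0)$, that this disc has at most $n_0^3$ points, and that $B(x,n_0/2)$ contains a switch with its center present. For $n\ge n_0/2$ put
\[
d_x(n)=1_{\mathcal N_x}\big(\phi^1_{B(x,n)}-\phi^0_{B(x,n)}\big)\big(\cC(x,n_0/4)\big),\qquad\delta(n)=\E d_0(n).
\]
Then $d_x(n)$ is nonincreasing in $n$, and $\delta(n_0)\ge1/2$. Let $D_n(s)$ be the average of $d_x(s)$ over $x\in\mathbb Z^2\cap B_n$. We claim that for $n\ge n_0$, with $C$ independent of $n_0$,
\begin{equation}\label{loss}
\delta(2n)\ge(1-C\epsilon_n^{9/10})\,\delta(n)\ge2^{-1/10}\delta(n).
\end{equation}

Let $x\in B_n$. Under $\phi^1_{B(x,2n)}$, the event $\cC(x,n/2)$ fails with probability at most $\beta_n$. When it holds we use (\ref{out}). When it fails, the law in $B(x,n/2)$ still dominates $\phi^0_{B(x,n/2)}$. Treating the free measure in the same way, we get
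\begin{equation}\label{rec}
d_x(2n)\ge d_x(n)-(\alpha_n+\beta_n)\,d_x(n/2).
\end{equation}

Assume (\ref{loss}) at all scales below $n$, and let $\max(n_0,\sqrt n)\le s\le n$. If $n_0\le s'\le s$ and $|x-x'|\ge10s'$, monotonicity and regularity give $\E[d_x(s)d_{x'}(s)]\le\delta(s')^2+e^{-s'}$. For $|x-x'|<10n_0$ we use the bound $1\le4\delta(n_0)^2$. Summing over dyadic $s'$,
\begin{equation}\label{conc}
\Var D_n(s)\le\frac C{n^2}\sum_{n_0\le s'\le s}s'^2\delta(s')^2+e^{-s}\le C\Big(\frac sn\Big)^2\delta(s)^2.
\end{equation}
Take $s=\epsilon_nn$. If $s\ge n_0$, then (\ref{rec}) and (\ref{conc}) give
\[
\delta(n)-\delta(2n)\le\E[(\alpha_n+\beta_n)D_n(s)]\le C\epsilon_n\delta(s)\le C\epsilon_n^{9/10}\delta(n).
\]
If $s<n_0$, the same bound follows from $d_x\le1$ and $\delta(n)\ge\epsilon_n^{1/10}/2$. This proves (\ref{loss}) for large $n_0$.

In particular $\delta(2n)/\delta(n)\to1$. Compare $D_{N/4}(4N)$ with the larger variable $D_{N/4}(s)$, where $s/N$ is small and fixed. Their means differ by $o(\delta(N))$, so (\ref{conc}) gives
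\begin{equation}\label{lln}
D_{N/4}(4N)/\delta(N)\to1\quad\text{in probability}.
\end{equation}

{\it Step 2: interfaces cost much more than $\delta$.} Let $|x-y|=s$. Let $e^{-\tau(x,y)}$ be the $\phi^0_{B(x,3s)}$-probability that the vertices nearest to $x$ and $y$ are joined by an open curve in $B(x,2s)$. Let $e^{-\tau^*(x,y)}$ be the $\phi^1_{B(x,3s)}$-probability that $x$ and $y$ are joined by a vacant curve in $B(x,2s)$. Set both costs to $0$ unless the environment is $s$-regular near $B(x,3s)$. Each cost is at most $Cs$ times the number of points in that disc, and its law depends only on $s$. Put
\[
\mu(s)=\|\tau\|_2/s,\qquad\mu^*(s)=\|\tau^*\|_2/s.
\]
By FKG, the cost of following a polygonal line with steps of length $s$, in a regular environment, is at most the sum of the costs of the steps. We claim that
\begin{equation}\label{big}
\min(\mu(n),\mu^*(n))/\delta(n)\to\infty.
\end{equation}

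Let $V=B_{2N}$, and let $\cF$ be the logarithm of the ratio of the wired and free partition functions in $V$. Regard $\cF$ as a function of the switches in $B_{N/2}$, with everything else fixed. It is increasing, because the density $w$ of $\phi^1_V$ with respect to $\phi^0_V$ is increasing. Its total range is $\log(\phi^0_V(Z)/\phi^1_V(Z))$, where all these centers are present and $Z$ is the event that all their spokes are closed. By (\ref{out}),
\[
\phi^1_V(Z)\ge\phi^0_V(Z\cap\cC(0,N)),\qquad\phi^1_V(Z)\ge\phi^1_V(\cC^*(0,N))\,\phi^0_V(Z).
\]
Build these circuits from steps of length $N/16$ along the circle of radius $3N/2$. Let $\mathcal R$ be the event that all these steps are regular. Then
\begin{equation}\label{range}
\E[1_{\mathcal R}\operatorname{range}\cF]\le CN\min\big(\mu(N/16),\mu^*(N/16)\big).
\end{equation}

Let $\nabla_Q\cF$ be the increment of $\cF$ when $\zeta_Q$ goes from $0$ to $1$. When $\zeta_Q=1$, it is at least $(\phi^1_V-\phi^0_V)(\omega_e)=\Cov_{\phi^0_V}(w,\omega_e)$ for each spoke $e$ of $Q$. For $x\in B_{N/4}$, a monotone coupling bounds $d_x(4N)$ by the sum of these covariances over the edges in $B(x,n_0/2)$. On $\mathcal N_x$, Lemma 1 bounds that sum by $C(n_0)\nabla_Q\cF$, for a switch $Q$ in this disc. Hence
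\[
\sum_Q\nabla_Q\cF\ge c(n_0)N^2D_{N/4}(4N).
\]
Now give these switches the parameter $p_0+u/N$, for $0\le u\le u_0$. The density of the new law is bounded in $L^2$ uniformly in $N$. So (\ref{lln}) remains true under it, and $\mathcal R$ remains likely. Integrating Russo's formula over $u$, we find that the left side of (\ref{range}) is at least $c(n_0)u_0N\delta(N)$ for large $N$. Since $u_0$ is arbitrary, (\ref{big}) follows. In particular $\mu(n),\mu^*(n)\ge n^{-1/10}$ for large $n$.

{\it Step 3: defects lower the cost.} When a cost at scale $N\le s^2$ is compared with costs at scale $s$, irregular environments contribute at most $e^{-s}$ to its $L^2$ norm. Using two steps of length $n$, we get for large $n$
\begin{equation}\label{mono}
\mu(2n)\le(1+1/n)\mu(n),\qquad\mu^*(2n)\le(1+1/n)\mu^*(n).
\end{equation}
Suppose now that $\E\alpha_n\ge\epsilon=\epsilon_n$, with $n$ large. Put $s=\epsilon^2n$ and $N=\epsilon^{-2/3}n$. We claim that
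\begin{equation}\label{gain}
\mu(N)\le(1-c\epsilon^{2/3})\,\mu(s).
\end{equation}

Let $\gamma=10^{-3}$, and cover $B_{2n}$ by a bounded number of discs of radius $\gamma n$. By a union bound and Euclidean invariance, there is $\ell\in[n/4,4n]$ with the following property. For any $z$ and $z'=z+(\ell,0)$, the $\phi^0_{B(z,6n)}$-probability that an open curve in $B(z,4n)$ joins $B(z,\gamma n)$ to $B(z',\gamma n)$ has mean at least $2c\epsilon$. Call $z$ a {\it shortcut} if this probability is at least $c\epsilon$ and the environment is $n$-regular near $B(z,6n)$. This happens with probability at least $c\epsilon/2$.

Consider the points $z\in20n\mathbb Z^2$ with first coordinate in $[N/4,N/2]$ and second coordinate at most $\gamma\sqrt{nN}$ in absolute value. Their number is of order $1/\epsilon$, and they are shortcuts independently. So the event $\mathcal S$ that one of them is a shortcut has probability at least $c$.

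To each such $z$ assign a route. It consists of the segments from $0$ to $z$ and from $z'$ to $(N,0)$, and the boundaries of the squares of half-side $2\gamma n$ around $z$ and $z'$. Traced with steps of length $s$, it has length at most
\[
N-\ell+4\gamma^2n+32\gamma n+Cs\le N-n/8.
\]
The open connections along the route, together with the curve of the shortcut, join the two ends. If there is no shortcut we use the straight route, of length $N$.

The cost of a route is a sum of $O(N/s)$ terms, each independent of all but a bounded number of the others. Its variance is thus at most $CNs\,\mu(s)^2$. Let $\Xi$ be the largest deviation of the cost of a route from its mean. Then
\[
\|\Xi\|_2\le C\sqrt{Ns/\epsilon}\;\mu(s)=C\epsilon^{1/6}n\,\mu(s).
\]
In a regular environment, FKG gives
\[
\tau(0,(N,0))\le\Big(N-\frac n8\,1_{\mathcal S}\Big)\mu(s)+\Xi+C\log n.
\]
The first term has $L^2$ norm at most $(N-cn)\mu(s)$, and the other two have norm $o(n\mu(s))$. This proves (\ref{gain}). If $\E\beta_n\ge\epsilon_n$, the same argument with vacant curves gives (\ref{gain}) for $\mu^*$.

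{\it Step 4: summation over scales.} Write $\epsilon(k)=\epsilon_{2^k}$ and
\[
T_k=\big[\,k-2\log_2(1/\epsilon(k)),\ k+\tfrac23\log_2(1/\epsilon(k))\,\big].
\]
Fix a large $k_0$, and let $k_1>k_0$. Discard those $k\in[k_0,k_1]$ to which Step 3 does not apply; they have $\epsilon(k)\le2^{-k/10}$. Discard also those with $T_k\not\subset[k_0,k_1]$. The discarded indices have $\sum\epsilon(k)^{9/10}\le C$.

Go through the remaining indices in order of decreasing $\epsilon(k)$, and select each one whose interval is disjoint from those already selected. Every remaining $k$ then satisfies $\epsilon(k)\le\min(\epsilon(i),2^{-|k-i|/3})$ for some selected $i$. Hence
\[
\sum_{k=k_0}^{k_1}\epsilon(k)^{9/10}\le C+C\sum_{i\text{ selected}}\epsilon(i)^{4/5}.
\]
Apply (\ref{gain}) on the selected intervals, (\ref{mono}) elsewhere, and (\ref{loss}) throughout. Between the scales $2^{k_0}$ and $2^{k_1}$, the logarithm of $\mu\mu^*/\delta^2$ increases by at most
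\[
C+\sum_{i\text{ selected}}\big(C\epsilon(i)^{4/5}-c\,\epsilon(i)^{2/3}\big)\le C,
\]
provided that $k_0$ is large. Letting $k_1\to\infty$ contradicts (\ref{big}). \qed

\stat{Proposition 2}{If $m(K)>0$, then $\limsup_n\E\phi^0_{B_{Mn}}(\cC(0,n))=1$ for some $M$.}

The last step of the proof is a quenched form of the renormalization inequalities of \cite{dst,dt}. The earlier steps find an environment in which it can be applied.

\medskip
\noindent{\it Proof.} Suppose that $m(K)>0$ and that the conclusion fails.

{\it Step 1: three crossing estimates.} A bounded number of copies of $\mathsf C_n$, placed along a square contour, produce a circuit in $A(0,100n)$. By tail triviality of $\phi^1$ and ergodicity of $\eta$, an infinite cluster exists almost surely. So $P_\infty(\cC^*(0,100n))\to0$, and weak FKG gives $P_\infty(\text{white }\mathsf C_n)\to0$. By (\ref{high}),
\begin{equation}\label{ord}
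P_\infty(\text{black }\mathsf C_n)\to1.
\end{equation}
Next, for every $M$,
\begin{equation}\label{white}
\liminf_nP_{Mn}(\text{white }\mathsf C_n)>0.
\end{equation}
Otherwise (\ref{high}) and (\ref{soft}) would give the conclusion of the proposition.

Finally, (\ref{ord}) implies $\E\beta_n\to0$. By Proposition 1, $\E\alpha_n\ge c$ along a subsequence. A union bound and Lemma 4 give $P_{Cn}(\text{black }\mathsf C_{n/100})\ge c$ along it. Let $r$ be a large fixed multiple of $n$, and place copies of this event along a contour in the middle of $A(0,r)$. By FKG, (\ref{soft}), Lemma 3 and (\ref{sub}),
\[
\E\phi^0_{A(0,r)}(\cC(0,r))\ge2c_1>0.
\]
From now on $r\to\infty$ along this sequence. Call $x$ a {\it seed} if $\phi^0_{A(x,r)}(\cC(x,r))\ge c_1$ and the environment is $r$-regular near $B(x,2r)$. This has probability at least $c_1/2$ and depends only on the points in $B(x,4r)$.

{\it Step 2: vacant circuits around many seeds.} Let $L=1000$ and $k=2L$. Build a tree of discs of depth $j$ with root $B_N$. Each disc $B(z,t')$ that is not a leaf has $k$ disjoint children of radius $t'/L$ inside $B(z,t'/4)$. The leaves have radius $t=\lambda r$, so $N=L^j\lambda r$. The constants $\lambda$ and $j$ are chosen below.

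To a disc $B(z,t')$ attach the event $\cC^*(z,t'/2)$. Let $\cD$ be the intersection of these events over the leaves. By FKG and (\ref{out}), generation by generation,
\[
\phi^0_{B_N}(\cD)\ge\prod_{\text{non-root discs}}\phi^0_{\text{parent}}(\text{event attached to the disc}).
\]
By (\ref{white}), Lemma 3 and (\ref{sub}), each factor has $\cL\le C_1$, with $C_1$ independent of $\lambda$ and $j$. Thus $\E\phi^0_{B_N}(\cD)\ge\exp(-2C_1k^j)$.

In the central part $B(z,t/4)$ of each leaf, fix $c\lambda^2$ disjoint discs of radius $4r$. Their centers are seeds independently. The probability that at least half of the leaves have no such seed is at most $\exp((\log2-c\lambda^2)k^j)$. Fix $\lambda$ so that this is below $\frac12\exp(-2C_1k^j)$ for all $j$.

Let $E_x$ be the black event $\mathsf C_{r/10}$ translated to $x$. A family of $b\le C\lambda L^j$ translates and rotations of it, placed along $\partial\Lambda_{0.6N}$, produces $\cC(0,N/2)$. Fix $j$ with $k^j/2\ge b+1$. From here on, constants may depend on $\lambda$ and $j$, but not on $r$.

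By the pigeonhole principle, there is a deterministic set $X$ of at least $k^j/2$ points, in distinct leaves, such that
\[
\E[\phi^0_{B_N}(\cD);\ \text{all }x\in X\text{ are seeds}]\ge c.
\]
Put
\[
\Gamma=\phi^0_{B_N}\big(\cD\mid\text{all edges in the discs }B(x,r),\ x\in X,\text{ are open}\big).
\]
Applying (\ref{in}) once for each seed gives $\E\Gamma\ge c_2>0$. The function $\Gamma$ is decreasing in $\zeta$.

{\it Step 3: choice of the environment.} Let $Y_x=-\log\phi^0_{B(x,8t)}(E_x)$. Choose $y=y(r)\ge0$ with
\[
\PP(Y_0>y)\le c_2/(2b)\le\PP(Y_0\ge y).
\]
Let $\mathcal G$ be the event that the corresponding cost is at most $y$ for each of the $b$ events along $\partial\Lambda_{0.6N}$. Then $\E[\Gamma1_{\mathcal G}]\ge c_2/2$.

For $x\in X$ put $G_x=1/(1+e^y\phi^0_{\text{leaf of }x}(E_x))$. Replacing the leaf measure by the translate of $\psi_{2t}$ centered at $x$ can only decrease $G_x$. By (\ref{soft}) and the choice of $y$, the decreased variable has mean at least $c$. Lemma 3 gives $\cL(G_x)\le C$.

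The $G_x$ are decreasing in $\zeta$ and involve only switches in $B_{N/3}$, on which $\mathcal G$ does not depend. FKG for those switches gives
\[
\E\Big[\Gamma1_{\mathcal G}\prod_{x\in X}G_x\Bigm|\xi\Big]\ge\E[\Gamma1_{\mathcal G}\mid\xi]\prod_{x\in X}\E[G_x\mid\xi].
\]
The first factor on the right is at least $c_2/4$ with probability at least $c_2/4$. By Markov's inequality, the product is at least $c$ except with probability $c_2/8$. So the left side has mean at least $c$. Hence there is $c_3>0$ such that, with probability at least $c_3$,
\begin{equation}\label{env}
\mathcal G\text{ holds},\qquad\Gamma\ge c_3,\qquad\phi^0_{\text{leaf of }x}(E_x)\le e^{-y}/c_3\quad(x\in X).
\end{equation}
Let $E=\bigcap_{x\in X}E_x$. By (\ref{ord}), we can fix an environment satisfying (\ref{env}) in which also $\phi^1(E)\ge1/2$, $\phi^1(\cD)=o(1)$, and all triangles meeting $B_N$ have diameter $o(r)$.

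{\it Step 4: contradiction.} On $\mathcal G$, FKG shows that $\cC(0,N/2)$ has $\phi^0_{B_N}$-probability at least $e^{-by}$, also conditionally on $\cD$. By (\ref{out}), $\phi^0_{B_N}(E)\ge\frac12e^{-by}$. The event $E$ depends only on the edges in the discs $B(x,r)$, so $\phi^0_{B_N}(\cD\mid E)\ge\Gamma$. Using (\ref{out}) in each leaf for the upper bound, we get
\[
\tfrac12c_3e^{-by}\le\phi^0_{B_N}(E\cap\cD)\le(e^{-y}/c_3)^{|X|}.
\]
Since $|X|\ge b+1$, the number $y$ stays bounded as $r\to\infty$. But then (\ref{out}) gives
\[
\phi^1(\cD)\ge\phi^0_{B_N}(\cD\cap\cC(0,N/2))\ge c_3e^{-by}\ge c,
\]
contrary to $\phi^1(\cD)=o(1)$. \qed

\noindent{\it Proof of the Theorem.} Let $m(K)>0$. By Proposition 2, the hypothesis of Lemma 2 holds at $K$. It is a strict inequality in a finite volume, so by dominated convergence it also holds at some $K'<K$. Hence $m(K')>0$ and $K>K_c$. This proves $m(K_c)=0$.

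For $K>K_c$, the circuits given by Lemma 2 imply $\phi^0=\phi^1$. For $K\le K_c$, the measure $\phi^1$ has no infinite cluster. This implies both $\phi^0=\phi^1$ and uniqueness of the Potts Gibbs state \cite{ghm}. So (ii) holds.

The function $m$ is a decreasing limit of continuous nondecreasing functions, given by wired discs. It is therefore right-continuous. Let $K>K_c$, with $K'$ as above. At $K'$, and hence uniformly on $[K',K]$, the unit square is surrounded in $B_r$ by a circuit of an infinite cluster with probability tending to $1$ as $r\to\infty$. Thus on $[K',K]$ the function $m$ is the uniform limit of
\[
\E\sum_{x\in\eta\cap[0,1]^2}\phi^0(x\leftrightarrow\partial B_r).
\]
Each of these is left-continuous, as an increasing limit of continuous nondecreasing functions given by free discs. This completes (i).

For (iii), exchange open with vacant, black with white, and free with wired in Lemmas 2--4 and Proposition 2. The soft boundary is now obtained by dividing the outer activities by $\varepsilon$, which makes open circuits likely outside $\Lambda_R$. Inequalities (\ref{out}), (\ref{in}) and (\ref{soft}) hold after the exchange, and Proposition 1 is symmetric, so the proofs are unchanged. If $\phi^0$ had an unbounded vacant component at $K_c$, then at some $K>K_c$ every bounded set would be surrounded by a vacant circuit under $\phi^1$. This contradicts $m(K)>0$.

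So at $K_c$ every bounded set is surrounded by an open circuit, while all clusters are finite. For infinitely many integers $i$, the segment $[i,i+1]\times\{0\}$ therefore meets a cluster of diameter at least $i$. By the Borel-Cantelli lemma the probabilities of these events have infinite sum. Translation invariance gives the infinite mean. \qed

The theorem covers all the cases simulated in \cite{lima}. It confirms the continuous transitions reported for $q=4$, and for $q=6$ and $8$ with $a=0.5$ and $1$. It also shows that the infinite system has no first-order range of $a$. The first-order signals at $a=0$ and the threshold $0.20\le a_c\le0.27$ are thus effects of finite size.

The switches show what the argument from Euler's formula \cite{jc,bv} leaves out. A center adds one vertex and three edges, so it does not change the mean coordination number. It nevertheless changes the difference of the wired and free free energies, always with the same sign, and the centers are present independently.

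\head{Conclusion}

We have proved that the Potts model on the two-dimensional VDRL has a continuous magnetization and a unique critical Gibbs state, for every number of states and every $a\ge0$. At the critical point finite clusters of arbitrarily large diameter surround every site. The proof uses only that $ce^{-Cr}\le J(r)\le C$, so it applies to every measurable coupling function with these bounds. It gives neither the critical exponents nor the system size at which the first-order signals disappear, and both remain open.

\end{document}
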